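\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sU}{\mathsf U}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator*{\mean}{mean}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Lipschitz homeomorphs of $C(K)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact metric space $K$ with $K^{(\omega)}\neq\emptyset$, in particular for $K=[0,\omega^\omega]$, we construct continuum many pairwise non-isomorphic Banach spaces which are Lipschitz homeomorphic to $C(K)$. Hence $c_0$ is, up to isomorphism, the only infinite-dimensional separable $C(K)$ space determined by its Lipschitz structure.
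\end{abstract}
\maketitle

\section{Introduction}

All Banach spaces below are real. Two of them are \emph{Lipschitz homeomorphic}, in short $X\sim Y$, if there is a bijection $F:X\to Y$ such that $F$ and $F^{-1}$ are Lipschitz. Linear isomorphism is denoted by $X\simeq Y$. A space $X$ is \emph{determined by its Lipschitz structure} if $Y\sim X$ implies $Y\simeq X$.

Godefroy, Kalton and Lancien~\cite{GKL} proved that $c_0$ is determined by its Lipschitz structure. By the classification of Bessaga and Pe\l czy\'nski~\cite{BP} and Milutin (see~\cite{Rosenthal}), this covers exactly those infinite compact metric spaces $K$ for which $K^{(\omega)}=\emptyset$. The next isomorphism class is that of $C([0,\omega^\omega])$. Our main result (Theorem~\ref{t:main}) shows that the conclusion fails for this space. It then fails for all the remaining separable $C(K)$ spaces, each of which has continuum many non-isomorphic Lipschitz homeomorphs (Corollary~\ref{c:dichotomy}). We know of no earlier answer for any countable $K$ with $K^{(\omega)}\neq\emptyset$.

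The known nonlinear results on $C(K)$ with $K$ countable are rigidity statements. Johnson, Lindenstrauss and Schechtman~\cite{JLS} showed that a $C(K)$ space uniformly homeomorphic to $c_0$ is isomorphic to it. Dutrieux~\cite{Dutrieux} bounded the Szlenk index of the Lipschitz homeomorphs of a given space with separable dual. Proch\'azka and S\'anchez-Gonz\'alez~\cite{PS} proved that an embedding of $C([0,\omega^\alpha])$ into $C(K)$ with distortion less than $2$ forces $K^{(\alpha)}\neq\emptyset$.

Non-isomorphic Lipschitz homeomorphic Banach spaces were first found by Aharoni and Lindenstrauss~\cite{AL}. Their spaces are not separable. Separable examples were obtained only recently by OpenAI~\cite{O1,O2}, see also~\cite{Tanaka}. There, both spaces are built for the purpose from Lipschitz-free spaces or variants of them. In our problem one of the two spaces is prescribed.

Our examples come from preduals of $\ell_1$ in which every coordinate is asymptotically the average of many earlier ones. Like the spaces of Benyamini and Lindenstrauss~\cite{BL} and of Gasparis~\cite{Gasparis}, they are not complemented in any $C(K)$: a linear representation loses a fixed amount at each generation of averages. A nonlinear map can avoid this loss in two situations. If a coordinate is perturbed at the same scale as everything it depends on, we store it directly. If it is perturbed at a much smaller scale, there is room to replace the arithmetic mean by a rapidly oscillating mean, which contracts the accumulated loss (Lemma~\ref{l:mean}). The averages are so long that, as in Tsirelson-type constructions, the intermediate situation is rare (Lemma~\ref{l:count}).

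One ingredient is taken from~\cite{O2}: the shift~\eqref{e:shift}, with weights that vary logarithmically slowly with the size of the shifted data. We use no theorem of~\cite{O1,O2}.

Section~\ref{s:main} contains the statement and the proof of the main theorem. Section~\ref{s:concluding} draws the consequences for general $K$.

\section{Main theorem}\label{s:main}

\begin{thm}\label{t:main}
There are isometric preduals $X_1,X_2,\dots$ of $\ell_1$ such that the spaces $X_I=(\sum_{i\in I}X_i)_{c_0}$, $I\subset\N$, have the following properties.
\begin{itemize}
\item[a)] $X_I\oplus C([0,\omega^\omega])\sim C([0,\omega^\omega])$ for every $I$.
\item[b)] If $I\setminus I'$ is infinite and $K$ is a Hausdorff compact space, then $X_I$ is not isomorphic to a complemented subspace of $X_{I'}\oplus C(K)$.
\end{itemize}
\end{thm}

Each $X_i$ will be isomorphic to $c_0$. We first define these spaces and show that their linear factorizations through $C(K)$ spaces have large norm. We then show that they are Lipschitz factors of spaces of continuous functions with one absolute constant.

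\subsection{Averaging spaces}

\begin{defn}\label{d:X}
Let $N\geq1$ and $n_0,\dots,n_N\geq2$ be integers ($n_0$ is only used later). Consider the finite rooted tree whose root has height $N$ and in which each vertex of height $h\geq1$ has $n_h$ children, all of height $h-1$. Number its vertices $1,\dots,k$ so that each vertex $l$ forms, together with its descendants, an interval with last element $l$.

Let $\Sigma=\N\cup\N^2\cup\dots\cup\N^k$, ordered by extension $\preceq$. Let $s\in\Sigma$ have length $l$. The \emph{height} of $s$ is that of the vertex $l$. The \emph{inputs} of $s$ are the initial segments $s|l'$, where $l'$ is a child of $l$. The set $T(s)$ consists of $s$ and all $s|l'$, where $l'$ is a descendant of $l$. The letter $\beta$ always runs through the inputs of the node under discussion, and empty means are $0$. For $x:\Sigma\to\R$ put
\[
\psi_s(x)=\mean_\beta x_\beta,\qquad c_s(x)=x_s-\psi_s(x).
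\]
The \emph{averaging space} with these parameters is $X=\{x: (c_s(x))_s\in c_0(\Sigma)\}$ with the supremum norm.
\end{defn}

Each $T(s)$ is an interval in the chain of initial segments of $s$. If $\beta\prec\beta'$ are inputs of $s$, then all members of $T(\beta')$ properly extend $\beta$.

We have $\frac12\norm{c(x)}_\infty\leq\norm x\leq(N+1)\norm{c(x)}_\infty$, so $X$ is $2(N+1)$-isomorphic to $c_0$. Call $\Gamma\subset\Sigma$ \emph{hereditary} if it is finite and closed under taking nonempty initial segments. For such $\Gamma$, restriction to $\Gamma$ is an isometry of
\[
X_\Gamma=\{x: c_s(x)=0\text{ for }s\notin\Gamma\}
\]
onto $\ell_\infty(\Gamma)$. Hence the evaluations $x\mapsto x_s$ are isometrically equivalent to the basis of $\ell_1$. Their span contains all $c_s$ and is therefore dense in $X^*$. So $X^*=\ell_1$ isometrically.

\begin{lem}\label{l:linear}
Let $X$ be an averaging space with $n_h\geq N$ for all $h$. Let $Z$ be a $c_0$-sum of averaging spaces all of whose parameters $n_h$ are at least $k^2$, and let $L$ be locally compact. If operators $J:X\to C_0(L)\oplus_\infty Z$ and $Q:C_0(L)\oplus_\infty Z\to X$ satisfy $QJ=\mathrm{Id}_X$, then $\norm J\norm Q\geq N/7$.
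\end{lem}

\begin{proof}
Assume $\norm J=1$. We regard $Z$ as a space of functions on the disjoint union of the index sets of its summands. Let $\Gamma_0\subset\dots\subset\Gamma_k$ be hereditary subsets of this union, and let $v_l\in B_Z$ have $c(v_l)$ supported in $\Gamma_l\setminus\Gamma_{l-1}$. Then $v=\sum_{l=1}^kv_l$ has norm at most $4$. Indeed, for every node $s$ we have $\abs{c_s(v)}\leq2$, and fewer than $k$ of the intervals $T(\beta)$ meet two of the sets $\Gamma_l\setminus\Gamma_{l-1}$. For these inputs $\abs{v_\beta}\leq k$, and for the others $\abs{v_\beta}\leq1$.

Let $d_s\in X$ be given by $c(d_s)=1_{\{s\}}$, so that $\norm{d_s}=1$. Write $Jd_s=(f_s,z_s)$ and put
\[
g_s=\operatorname{sign}(f_s)\,(\abs{f_s}-1/N)_+,\qquad y_s=(g_s,z_s).
\]
As $r\to\infty$, the vectors $d_{s^\frown r}$ tend weakly to $0$. So do the $y_{s^\frown r}$, since $g_{s^\frown r}\to0$ boundedly and pointwise. Also $c_{s^\frown r}\to0$ weak$^*$. Given $\varepsilon>0$, we can therefore choose successively $s_1\prec\dots\prec s_k$ so that $\abs{c_{s_l}(Qy_{s_m})}\leq\varepsilon$ for $l\neq m$, and so that the $z_{s_l}$ are within $1/k$ of vectors $v_l$ as above. Thus $\norm{\sum z_{s_l}}\leq5$.

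Let $(e_l)$ be the unit vector basis of $X_{\{s_1,\dots,s_k\}}=\ell_\infty^k$. Then $d_{s_k}=e_k$, and $d_{s_l}=e_l+d_{s_{l'}}/n_h$ if $l$ is a child of a vertex $l'$ of height $h$. So every $\phi\in B_{X^*}$ satisfies
\[
\sum_l(\abs{\phi(d_{s_l})}-1/N)_+\leq\sum_l\abs{\phi(e_l)}\leq1 .
\]
This gives $\norm{\sum g_{s_l}}\leq1$.

Finally $x_{s_k}=\sum_l m_lc_{s_l}(x)$ for $x\in X$, where the weights $m_l>0$ add up to $1$ on each height. We apply this to $x=Q\sum y_{s_l}$. Since $\norm{y_s-Jd_s}\leq1/N$, we have $c_s(Qy_s)\geq1-2\norm Q/N$. Letting $\varepsilon\to0$ we obtain $5\norm Q\geq(N+1)(1-2\norm Q/N)$, and the claim follows.
\end{proof}

\subsection{A nonlinear mean}

In the next lemma $\R^P$ carries the supremum norm.

\begin{lem}\label{l:mean}
For every $P\in\N$ there are smooth maps $z:\R^P\to\R$ and $G:\R^P\to\R^P$ with the following properties.
\begin{itemize}
\item[(i)] $\nabla z(\zeta)$ is a probability vector for each $\zeta$, and the second derivatives of $z$ are bounded.
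\item[(ii)] $\norm{G(\zeta)-\zeta}\leq4$. For $0\leq\chi\leq1$ the map $G_\chi=(1-\chi)\mathrm{Id}+\chi G$ is a diffeomorphism, $\norm{DG_\chi}\leq41$ and $\norm{(DG_\chi)^{-1}}\leq17$.
\item[(iii)] If $\xi'=DG(\zeta)\xi$, then $\nabla z(\zeta)\cdot\xi=\mean_i\xi'_i$, and
\[
\abs{\xi_i-\nabla z(\zeta)\cdot\xi}\leq\tfrac15\norm{\xi'}\qquad\text{whenever }\partial_iz(\zeta)>0 .
\]
\end{itemize}
\end{lem}

\begin{proof}
Take smooth nondecreasing functions $g_0,g_1$ with $g_j(0)=0$ and $g_j(d+1)=g_j(d)+1$. We require that $g_0'>0$ exactly on $(0,\frac1{20})+\Z$, that $g_1'=10$ on this set, and that $\frac14\leq g_1'\leq10$ everywhere. Define $z=z(\zeta)$ by
\[
\sum_ig_0(\zeta_i-z)=\tfrac12 .
\]
At a solution some term is not an integer, and so it has a positive derivative. Hence the solution is unique and smooth, and $\partial_iz=g_0'(d_i)/\sum_{i'}g_0'(d_{i'})$, where $d_i=\zeta_i-z$. This gradient is invariant under adding constant vectors and integer vectors of sum zero. These form a cocompact subgroup, which proves (i).

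Put
\[
G(\zeta)_i=z+g_1(d_i)-\mean_{i'}g_1(d_{i'}).
\]
Since $\abs{g_j(d)-d}\leq1$, we get $\abs{\mean d_i}\leq2$ and $\norm{G(\zeta)-\zeta}\leq4$. Let $\bar\xi=\nabla z\cdot\xi$ and $\xi'=DG_\chi\xi$. Then
\[
\xi_i'=\bar\xi+k_i(\xi_i-\bar\xi)-\chi\mean_{i'}g_1'(d_{i'})(\xi_{i'}-\bar\xi),\qquad k_i=1-\chi+\chi g_1'(d_i)\in[\tfrac14,10],
\]
so $\norm{\xi'}\leq41\norm\xi$. Among the numbers $\xi_i-\bar\xi$ there is a nonnegative one and a nonpositive one. Taking differences of coordinates of $\xi'$, we get $k_i\abs{\xi_i-\bar\xi}\leq2\norm{\xi'}$ for all $i$. Moreover $\mean\xi'_i=\bar\xi+(1-\chi)\mean(\xi_i-\bar\xi)$. These two facts give $\norm\xi\leq17\norm{\xi'}$, and for $\chi=1$ they give (iii). Being a proper local diffeomorphism of $\R^P$, the map $G_\chi$ is a diffeomorphism.
\end{proof}

\subsection{Construction of the homeomorphism}

Let $X$ be an averaging space. When dealing with a node $s$ of height $h$ we write
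\[
n=n_h,\qquad P=n^2,\qquad R=n^3 .
\]

\begin{defn}
We define disjoint countable sets $D_s$ of \emph{registers} by induction on the height of $s$. A \emph{block at $s$} is a triple $o=(s,j,\mu)$, where $j\in\Z$ and $\mu=(\mu_m)$ is a family of nonnegative integers indexed by $\bigcup_\beta D_\beta$, with $\sum\mu_m\leq P$. To each block we attach $P$ new registers, and we write $\delta\in o$ for these. For each $m$, exactly $\mu_m$ of them have the \emph{predecessor} $\delta^-=m$. The remaining ones have no predecessor. The set $D_s$ consists of the registers of all blocks at $s$, and $D=\bigcup_sD_s$. The \emph{path} $[\delta]$ consists of $\delta$ and its iterated predecessors, listed so that $\delta$ comes last. It has at most $N+1$ members.

Let $C_0(D)$ be the space of all $\zeta:D\to\R$ with $(\zeta_\delta-\zeta_{\delta^-})_\delta\in c_0(D)$, under the supremum norm. Here $\zeta_{\delta^-}=0$ if $\delta$ has no predecessor. Let $W$ be the space of null families $w_{\delta,r}=(\omega_{\delta,r},u_{\delta,r})\in\R^2$, indexed by $D\times\N$, with the norm
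\[
\norm w=\sup_{\delta,r}\max\Big(\Big|\sum_{\delta'\in[\delta]}\omega_{\delta',r}\Big|,\ \abs{u_{\delta,r}}\Big).
\]
We write $w_s$ for the restriction of $w$ to $D_s\times\N$. Note that $\norm w_\infty\leq2\norm w$.
\end{defn}

Declare all the sets $\{\delta':\delta\in[\delta']\}$ clopen. Then $D$ becomes a countable locally compact space with $D^{(N+1)}=\emptyset$, and $C_0(D)$ has its usual meaning. Also $W$ is isometric to $c_0(C_0(D))\oplus_\infty c_0$, hence to $C_0(D)\oplus_\infty W$.

\begin{prop}\label{p:key}
There is an absolute constant $C$ with the following property. For every $N$ one can choose $n_0,\dots,n_N$, larger than any given number, so that there is a bijection
\[
F:X\oplus_\infty W\to C_0(D)\oplus_\infty W
\]
such that $F(0)=0$ and both $F$ and $F^{-1}$ are $C$-Lipschitz.
\end{prop}

We define $F$ now and prove the proposition in the next subsection. Fix a hereditary set $\Gamma$. Let $M_\Gamma$ be the space of $p=(x,w)$ with $x\in X_\Gamma$ and $w_s=0$ for $s\notin\Gamma$. Let $V_\Gamma$ be the space of $(\zeta,w')\in C_0(D)\oplus_\infty W$ with $w'_s=0$ and $\zeta_\delta=\zeta_{\delta^-}$ for $s\notin\Gamma$, $\delta\in D_s$. We construct maps $F^\eta:M_\Gamma\to V_\Gamma$ depending on a regularizing parameter $\eta\geq0$. The number $\kappa\geq4$ is an absolute constant to be fixed later.

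\smallskip\noindent\textbf{Scales.}
Let $p\in M_\Gamma$. Put $a_s=\max(\abs{c_s},\norm{w_s}_\infty,\eta)$ for $s\in\Gamma$, and $a_s=0$ for $s\notin\Gamma$. For all $s\in\Sigma$ put
\begin{align*}
\sigma_s&=\big(\mean_\beta x_\beta^2\big)^{1/2},\qquad A_s=\max_{s'\in T(s)}\max(a_{s'},\kappa\sigma_{s'}),\\
t_s&=\max\big(\{a_{s'}:s'\succeq s\}\cup\{A_{s'}:\text{all members of }T(s')\text{ properly extend }s\}\big).
\end{align*}
On $X_\Gamma$, the value $x_s$ depends only on the length of $s$ and on the initial segments of $s$ in $\Gamma$. So these maxima involve only finitely many distinct functions of $p$, and $A_s$, $t_s$ are $\kappa$-Lipschitz. We have $t_s=0$ for $s\notin\Gamma$, and
\begin{equation}\label{e:order}
\abs{x_s}\leq2A_s,\qquad\abs{\psi_s}\leq A_s/\kappa,\qquad t_\beta\geq t_s,\qquad t_\beta\geq A_{\beta'}
\end{equation}
for inputs $\beta\prec\beta'$ of $s$. Call $s$ \emph{flat} if $A_s\leq2t_s$.

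\begin{lem}\label{l:count}
Let $s\in\Sigma$ and $\Lambda\geq1$. The sum of $A_\beta$ over the non-flat inputs of $s$ is at most $2A_s$. At most $1+\log_2\Lambda$ non-flat inputs satisfy $\min(t_\beta,A_s)\leq\Lambda t_s$.
\end{lem}

\begin{proof}
By~\eqref{e:order}, a non-flat input satisfies $A_\beta>2t_s$, and $A_\beta>2A_{\beta'}$ for all later inputs $\beta'$. This gives the first claim. Among the inputs counted in the second claim, all but the earliest one have $2t_s<A_\beta\leq\Lambda t_s$.
\end{proof}

\noindent\textbf{Cut-off functions.}
We fix the following smooth functions with values in $[0,1]$ and with derivatives bounded by an absolute constant.
\begin{itemize}
\item A function $\vartheta$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[4,\infty)$.
\item Functions $\varphi_j,\tilde\varphi_j$ on $\R$, $j\in\Z$, such that $\sum\varphi_j=1$, $\tilde\varphi_j=1$ on the support of $\varphi_j$, and $\tilde\varphi_j=0$ outside $[j,j+4]$.
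\item Functions $\lambda_i,\tilde\lambda_i$ on $[0,\infty)$, $i=0,1,\dots$, with the same three properties. In particular $\lambda_0=\tilde\lambda_0=1$ on $[0,1]$.
\end{itemize}

We now define $(\zeta,w')=F^\eta(p)$ on $D_s$ by induction on the height of $s$. If $t_s=0$, put $w_s'=0$ and $\zeta_\delta=\zeta_{\delta^-}$ on $D_s$. If $t_s>0$, we carry out the four steps below, which also produce a finitely supported probability vector $(b_\delta)_{\delta\in D_s}$. By~\eqref{e:order}, these vectors are already defined for the inputs of $s$.

\smallskip\noindent\textbf{Step 1: the number to be stored.}
Put
\[
\theta_s=\vartheta(A_s/t_s),\qquad v_s=c_s+\theta_s\psi_s .
\]
Then $\abs{v_s}\leq2t_s$, and $v_s=x_s$ if $s$ is flat.

\smallskip\noindent\textbf{Step 2: the choice of blocks.}
For $j\in\Z$, an input $\beta$ and $m\in D_\beta$ put
\[
\pi^j_\beta=\big(1-\vartheta(t_\beta/R^{j+5})\big)\big(1-\vartheta(A_s/R^{j+5})\big),\qquad B^j_m=\pi^j_\beta\,b_m/n .
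\]
For a block $o=(s,j,\mu)$ put
\[
q_o=\varphi_j(\log_Rt_s)\prod_m\lambda_{\mu_m}(PB_m^j),\qquad
\chi_o=\tilde\varphi_j(\log_Rt_s)\prod_m\tilde\lambda_{\mu_m}(PB_m^j).
\]
Since $\sum_mB^j_m\leq1$, we have $\sum_oq_o=1$. Only finitely many $\chi_o$ are nonzero, and $\chi_o=1$ whenever $q_o>0$. We write $\chi_\delta=\chi_o$ for $\delta\in o$. Only the indices $j$ with $R^j\leq t_s\leq R^{j+4}$ matter, and for these
\begin{equation}\label{e:far}
\pi^j_\beta>0\ \Rightarrow\ \min(t_\beta,A_s)>2Rt_s,\qquad\quad
\pi^j_\beta<1\ \Rightarrow\ \min(t_\beta,A_s)<4R^5t_s .
\end{equation}

\noindent\textbf{Step 3: two shifts.}
For $f\in c_0(D_s)$ let $\langle f\rangle=\sum_oq_o\mean_{\delta\in o}f_\delta$. Put $\alpha_0=v_s$, $\alpha_r=\langle u_{\cdot,r}\rangle$ for $r\geq1$, and
\begin{equation}\label{e:shift}
\tilde u_{\delta,r}=u_{\delta,r}+\chi_\delta(\alpha_{r-1}-\alpha_r).
\end{equation}
Then $\langle\tilde u_{\cdot,r}\rangle=\alpha_{r-1}$, and this formula inverts the map $(v_s,u)\mapsto\tilde u$ on $c_0(D_s\times\N)$.

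Let $\tilde w=(\omega,\tilde u)$, and let $\mathbf e_\delta\in\R^2$ be the Euclidean unit vector in the direction of $(1-\chi_\delta,\chi_\delta)$. We shift the components along $\mathbf e_\delta$:
\[
\gamma_\delta=\mathbf e_\delta\cdot\tilde w_{\delta,1},\qquad
w'_{\delta,r}=\tilde w_{\delta,r}+\big(\mathbf e_\delta\cdot(\tilde w_{\delta,r+1}-\tilde w_{\delta,r})\big)\,\mathbf e_\delta .
\]
For fixed $q$ and $\chi$, the map $\mathcal L_s:(v_s,w_s)\mapsto(\gamma,w_s')$ is a surjective linear isomorphism. In the supremum norms, $\norm{\mathcal L_s}$ and $\norm{\mathcal L_s^{-1}}$ are bounded by an absolute constant. If $\chi_\delta=1$, then $\gamma_\delta=\tilde u_{\delta,1}$. Hence $\langle\gamma\rangle=v_s$.

\smallskip\noindent\textbf{Step 4: the nonlinear mean.}
For each block $o=(s,j,\mu)$ we define $\zeta_o=(\zeta_\delta)_{\delta\in o}$ and $(b_\delta)_{\delta\in o}$ by
\begin{equation}\label{e:zeta}
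R^jG_{\chi_o}(R^{-j}\zeta_o)=(\zeta_{\delta^-}+\gamma_\delta)_{\delta\in o},\qquad
b_\delta=q_o\,(\partial_\delta z)(R^{-j}\zeta_o).
\end{equation}

This completes the definition. The formulas give
\begin{equation}\label{e:two}
\begin{aligned}
\chi_\delta=1&\ \Rightarrow\ \omega'_{\delta,r}=\omega_{\delta,r},\\
\chi_\delta=0&\ \Rightarrow\ \omega'_{\delta,r}=\omega_{\delta,r+1}\ \text{ and }\ \zeta_\delta-\zeta_{\delta^-}=\omega_{\delta,1}.
\end{aligned}
\end{equation}
In particular $F^\eta(p)\in V_\Gamma$. From now on the constants in $O(\cdot)$ are absolute. They do not depend on $\kappa$, $N$, the $n_h$, $\Gamma$ or $\eta$. By Lemma~\ref{l:mean}(ii),
\begin{equation}\label{e:size}
\norm{w'_s}_\infty=O(t_s),\qquad\zeta_\delta-\zeta_{\delta^-}=O(t_s)\quad(\delta\in D_s).
\end{equation}

\subsection{Lipschitz estimates}

Let $\eta>0$ and $\tau(p)=(t_s,A_s)_{s\in\Gamma}$. Steps 1--4 make sense when $\tau$ is an independent variable with positive coordinates. They define a map $\mathcal F$ with $F^\eta(p)=\mathcal F(p,\tau(p))$. By induction on the height, locally only finitely many $\chi_o$ are nonzero, so $\mathcal F$ is smooth.

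For fixed $\tau$, the map $\mathcal F(\cdot,\tau)$ is a diffeomorphism of $M_\Gamma$ onto $V_\Gamma$. Indeed, $q$, $\chi$ and $b$ are smooth functions of $(\zeta,\tau)$. So~\eqref{e:zeta} recovers $\gamma$, the operators $\mathcal L_s^{-1}$ recover $(v,w)$, and the recursion $x_s=v_s+(1-\theta_s)\psi_s$ recovers $x$.

Fix $p_0\in M_\Gamma$, and let $p,p'$ be close to $p_0$. All quantities are now evaluated at $(p_0,\tau(p_0))$. A dot denotes the differential at this point applied to $(p-p',\tau(p)-\tau(p'))$. Thus
\begin{equation}\label{e:strict}
F^\eta(p)-F^\eta(p')=\dot{\mathcal F}+o(\norm{p-p'})\qquad\text{as }p,p'\to p_0 .
\end{equation}
We put
\[
\sS=\norm{p-p'},\quad\sT=\norm{\dot{\mathcal F}},\quad\sH=\max_{s\in\Gamma}\abs{\dot v_s},\quad
\varepsilon=\frac1{\kappa(N+1)},\quad\sE=\varepsilon(\sS+\sT),\quad\sU=(N+1)\sE .
\]
Note that $\abs{\dot t_s},\abs{\dot A_s}\leq\kappa\sS$. A smooth function with values in $[0,1]$ has differential zero wherever it equals $0$ or $1$. We use this for $\theta_s$ and $\chi_o$ without further mention.

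\begin{lem}\label{l:slow}
If $n_0,\dots,n_N$ are chosen successively large enough, depending only on $\kappa$ and $N$, then the following hold for every $s\in\Gamma$.
\begin{itemize}
\item[(i)] $8\kappa+3+5\log_2R\leq\varepsilon n$.
\item[(ii)] $t_s\big(\sum_o\abs{\dot q_o}+\sup_o\abs{\dot\chi_o}\big)\leq\sE$, where $o$ runs through the blocks at $s$.
\item[(iii)] If $o=(s,j,\mu)$ and $\chi_o>0$, then $\sum_m\abs{\mu_m/P-B^j_m}\leq\varepsilon$, and $b_m>0$ whenever $\mu_m>0$.
\end{itemize}
\end{lem}

\begin{proof}
We argue by induction on the height $h$ and prove one more statement along the way. There is $C_h$, depending only on $\kappa,N,n_0,\dots,n_h$, such that at most $C_h$ of the numbers $b_\delta$, $\delta\in D_s$, are nonzero, and
\[
t_s\sum_{\delta\in D_s}\abs{\dot b_\delta}\leq C_h(\sS+\sT).
\]
Put $C_{-1}=0$. Statement (i) holds for large $n$.

Let $R^j\leq t_s\leq R^{j+4}$. The inductive hypothesis and~\eqref{e:far} give
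\[
\sum_m\abs{\dot B^j_m}=O\Big(\frac{\kappa+C_{h-1}}{Rt_s}\Big)(\sS+\sT).
\]
Differentiate the products in Step 2 and use $\sum\lambda_i=\sum\varphi_j=1$. The left-hand side of (ii) is then
\[
O\Big(\frac\kappa{\log R}+\frac{(\kappa+C_{h-1})P}R\Big)(\sS+\sT),
\]
which is at most $\sE$ for large $n$.

If $\chi_o>0$, then $\mu_m\leq PB_m^j\leq\mu_m+4$ for all $m$. At most $nC_{h-1}$ of the $B_m^j$ are nonzero, so the sum in (iii) is at most $4C_{h-1}/n$. This gives (iii) for large $n$. It also shows that at most $5^{1+nC_{h-1}}$ blocks at $s$ have $\chi_o>0$.

Now fix $n=n_h$. If $q_o>0$, then $R^{-j}\leq R^4/t_s$. So the existence of $C_h$ follows from~\eqref{e:zeta}, statement (ii) and Lemma~\ref{l:mean}(i).
\end{proof}

We fix such numbers $n_h$.

\begin{lem}\label{l:local}
If $\kappa$ is a large enough absolute constant, then $\sT=O(\sS)$ and $\sS=O(\sT)$ for all $p,p'$ in a neighbourhood of $p_0$.
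\end{lem}

\begin{proof}
We will show that
\[
\sT=O(\sS+\sU)\qquad\text{and}\qquad\sS=O(\sT+\sU).
\]
This suffices, because $\sU=(\sS+\sT)/\kappa$. In computing the norms we only need the nodes of $\Gamma$ and their registers.

\smallskip\noindent\emph{Differentiated formulas.}
Since $\abs{v_s},\norm{w_s}_\infty\leq2t_s$, Lemmas~\ref{l:slow}(ii) and~\ref{l:mean}(ii) give
\begin{gather}
(\dot\gamma,\dot w_s')=\mathcal L_s(\dot v_s,\dot w_s)+O(\sE),\qquad\langle\dot\gamma\rangle=\dot v_s+O(\sE),\label{e:dL}\\
DG_{\chi_o}\dot\zeta_o=(\dot\zeta_{\delta^-}+\dot\gamma_\delta)_{\delta\in o}+O(\sE)\label{e:dG}
\end{gather}
in the supremum norms. Put
\[
\rho_o=\nabla z(R^{-j}\zeta_o)\cdot\dot\zeta_o,\qquad\rho_s=\sum_oq_o\rho_o=\sum_{\delta\in D_s}b_\delta\dot\zeta_\delta .
\]
Then $\abs{\rho_s}\leq\sT$. If $q_o>0$, then $\chi_o=1$. By~\eqref{e:dG} and Lemmas~\ref{l:mean}(iii) and~\ref{l:slow}(iii),
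\begin{equation}\label{e:rhoo}
\rho_o=\mean_\beta\pi_\beta^j\rho_\beta+\mean_{\delta\in o}\dot\gamma_\delta+O(\sE).
\end{equation}
Averaging with the weights $q_o$ and writing $\pi_\beta=\sum_j\varphi_j(\log_Rt_s)\pi^j_\beta$, we get
\[
\rho_s=\dot v_s+\mean_\beta\pi_\beta\rho_\beta+O(\sE).
\]

Let $\Delta_s=\dot x_s-\rho_s$. If $A_s<4t_s$, then all $\pi_\beta$ vanish by~\eqref{e:far}. If $A_s\geq4t_s$, then $\theta_s=0$ and $\dot v_s=\dot x_s-\mean\dot x_\beta$. Therefore
\begin{align}
A_s<4t_s&\ \Rightarrow\ \rho_s=\dot v_s+O(\sE),\label{e:A}\\
A_s\geq4t_s&\ \Rightarrow\ \Delta_s=\mean_\beta(\dot x_\beta-\pi_\beta\rho_\beta)+O(\sE).\label{e:B}
\end{align}
Also $\dot\theta_s=0$ unless $2<A_s/t_s<4$. So~\eqref{e:order} gives
\begin{equation}\label{e:theta}
\psi_s\dot\theta_s=O\big((\abs{\dot A_s}+\abs{\dot t_s})/\kappa\big).
\end{equation}

If $\chi_\delta>0$ and $\delta$ has a predecessor, then $b_{\delta^-}>0$ by Lemma~\ref{l:slow}(iii), and so $\chi_{\delta^-}=1$. Hence:
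\begin{itemize}
\item[$(*)$] Every path consists of an initial part where $\chi=1$, at most one further register, and a final part where $\chi=0$. On the two parts, the identities~\eqref{e:two} also hold with dots.
\end{itemize}

\noindent\emph{The upper estimate.}
By~\eqref{e:theta} we have $\sH=O(\sS)$. So $\dot\gamma$ and $\dot w'$ are $O(\sS+\sU)$ in the supremum norm, by~\eqref{e:dL}.

In the case~\eqref{e:A} we have $\Delta_s=O(\sS+\sE)$. In the case~\eqref{e:B}, each term of the mean is the convex combination $\pi_\beta\Delta_\beta+(1-\pi_\beta)\dot x_\beta$. So the bound on $\abs{\Delta_s}$ increases by at most $O(\sE)$ from one height to the next. It follows that $\rho_s=O(\sS+\sU)$ for all $s$. By~\eqref{e:rhoo}, also $\rho_o=O(\sS+\sU)$ whenever $q_o>0$.

Let $\sD=\max\{\abs{\dot\zeta_\delta}:b_\delta>0\}$. If $\chi_o>0$, the right-hand side of~\eqref{e:dG} has norm at most $\sD+O(\sS+\sU)$, by Lemma~\ref{l:slow}(iii). Lemma~\ref{l:mean}(iii) now gives
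\[
\sD\leq\tfrac15\sD+O(\sS+\sU).
\]
Thus $\sD=O(\sS+\sU)$. By Lemma~\ref{l:mean}(ii), $\dot\zeta_\delta=O(\sS+\sU)$ whenever $\chi_\delta>0$.

Sums of $\dot\omega_{\cdot,r}$ over intervals of a path are at most $2\sS$ in modulus. So $(*)$ extends the bound $O(\sS+\sU)$ to all $\dot\zeta_\delta$ and to all path sums of $\dot\omega'_{\cdot,r}$. Hence $\sT=O(\sS+\sU)$.

\smallskip\noindent\emph{The lower estimate.}
By~\eqref{e:dG}, $\dot\gamma=O(\sT+\sU)$. By~\eqref{e:dL}, $\sH$ and $\norm{\dot w}_\infty$ are $O(\sT+\sU)$ as well. Then $(*)$ gives $\norm{\dot w}=O(\sT+\sU)$. It remains to estimate $\dot x$.

Every flat node $\beta$ satisfies $\abs{\dot x_\beta}\leq\sH$. Indeed, if $\beta\in\Gamma$, then $\dot x_\beta=\dot v_\beta$. If $\beta\notin\Gamma$, then $A_\beta=0$. Since $\eta>0$, the set $T(\beta)$ misses $\Gamma$, and so $x_\beta$ vanishes on $X_\Gamma$.

We next improve~\eqref{e:theta}. Near $p_0$, each of $A_s$ and $t_s$ is the maximum of those of its defining functions $a_{s'}$, $\kappa\sigma_{s'}$ which attain it at $p_0$. The functions $a_{s'}$ are $2$-Lipschitz. If $\kappa\sigma_{s'}$ attains the maximum, then $\kappa\sigma_{s'}=A_{s'}>0$, so $\sigma_{s'}$ is smooth near $p_0$. Separate the flat inputs of $s'$ from the others. By~\eqref{e:order} and Lemmas~\ref{l:count} and~\ref{l:slow}(i),
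\[
\abs{\dot\sigma_{s'}}\leq\frac1{\sigma_{s'}}\mean_\beta\abs{x_\beta}\abs{\dot x_\beta}
\leq\sH+\frac{4A_{s'}}{n\sigma_{s'}}\sS\leq\sH+\frac\varepsilon2\sS .
\]
So for $p,p'$ close enough to $p_0$ we have $\abs{\dot A_s},\abs{\dot t_s}\leq2\sS+\kappa\sH$. By~\eqref{e:theta},
\[
\psi_s\dot\theta_s=O(\sH+\sS/\kappa)=O(\sT+\sU).
\]

Suppose that $A_s<4t_s$. By Lemma~\ref{l:count} at most three inputs of $s$ are not flat, so $\abs{\dot\psi_s}\leq\sH+\sE$. From
\[
\dot x_s=\dot v_s+(1-\theta_s)\dot\psi_s-\psi_s\dot\theta_s
\]
we get $\Delta_s=O(\sT+\sU)$.

Suppose that $A_s\geq4t_s$, and consider the terms of the mean in~\eqref{e:B}. If $\pi_\beta=1$, the term equals $\Delta_\beta$. If $\beta$ is flat, the term is at most $\sH+\sT$ in modulus. By~\eqref{e:far} and Lemma~\ref{l:count}, there are at most $1+\log_2(4R^5)\leq\varepsilon n$ other inputs, and they contribute at most $\sE$ to the mean. Hence
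\[
\abs{\Delta_s}\leq\max\big(\sH+\sT,\ \max_\beta\abs{\Delta_\beta}\big)+O(\sE).
\]
By induction on the height, $\Delta_s=O(\sT+\sU)$ for all $s\in\Gamma$. So $\norm{\dot x}=O(\sT+\sU)$.
\end{proof}

To pass from local to global estimates we use two classical theorems. The first is Schauder's invariance of domain~\cite{GD}: an injective compact perturbation of the identity on an open subset of a Banach space is an open map. The second is John's version of the Hadamard--L\'evy theorem~\cite{John}: a local homeomorphism $f$ between Banach spaces with $\inf_p\liminf_{p'\to p}\norm{f(p')-f(p)}/\norm{p'-p}>0$ is a surjective homeomorphism.

\begin{proof}[Proof of Proposition~\ref{p:key}]
Let $\eta>0$. By Lemma~\ref{l:local} and~\eqref{e:strict}, there is an absolute constant $C$ such that
\begin{equation}\label{e:bilip}
C^{-1}\norm{p-p'}\leq\norm{F^\eta(p)-F^\eta(p')}\leq C\norm{p-p'}
\end{equation}
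in a neighbourhood of any $p_0$.

Let $\mathcal F_p$ and $\mathcal F_\tau$ be the partial differentials at $(p_0,\tau(p_0))$. The first one is invertible. Put
\[
\Phi(p)=p+\mathcal F_p^{-1}\mathcal F_\tau\,\tau(p).
\]
This is a finite-dimensional perturbation of the identity, and it is bi-Lipschitz near $p_0$ by Lemma~\ref{l:local}. So it is open there. By~\eqref{e:strict}, on small balls around $\Phi(p_0)$ the map $F^\eta\circ\Phi^{-1}$ differs from $\mathcal F_p$ by a map with arbitrarily small Lipschitz constant. Hence $F^\eta$ is a local homeomorphism. By John's theorem it is a homeomorphism of $M_\Gamma$ onto $V_\Gamma$. Adding up the local estimates along segments in $M_\Gamma$ and in $V_\Gamma$, we see that~\eqref{e:bilip} holds for all $p,p'\in M_\Gamma$.

As $\eta\to0$ we have $F^\eta\to F^0$ pointwise. At the nodes where $t_s>0$ for $\eta=0$, this follows from the continuity of the formulas. At the other nodes it follows from~\eqref{e:size}. So $F^0$ satisfies~\eqref{e:bilip}, and its range is closed.

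Let $y=(\zeta,w')\in V_\Gamma$ satisfy $w'_s\neq0$ for all $s\in\Gamma$, and let $F^\eta(p)=y$. If $\eta$ is small, then~\eqref{e:size} gives $t_s>\eta$ on $\Gamma$. So replacing $\eta$ by $0$ does not change any $t_s$. It changes $A_s$ only when $A_s\leq t_s$, and this affects none of Steps 1--4. Thus $F^0(p)=y$. Such $y$ are dense, so $F^0(M_\Gamma)=V_\Gamma$.

Finally, $F^0(0)=0$, and $F^0(p)$ does not change when $\Gamma$ is enlarged. We have therefore obtained a bijection satisfying~\eqref{e:bilip} between the dense subspaces $\bigcup_\Gamma M_\Gamma$ and $\bigcup_\Gamma V_\Gamma$. Its continuous extension is the required $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $N_0=0$ and $N_i=i(N_{i-1}+1)$. We choose successively averaging spaces $X_i$ of height $N_i$, built on trees with $k_i$ vertices, which satisfy Proposition~\ref{p:key}. We require all parameters $n_h$ of $X_i$ to be at least $N_i$, and at least $k_j^2$ for $j<i$. Let $W_i$ be the space $W$ associated with $X_i$.

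a) Let $E=(\sum_{i\in I}W_i)_{c_0}$. The maps of Proposition~\ref{p:key} fix $0$ and have a common constant. Applying them coordinatewise gives $X_I\oplus E\sim E$.

Now $E=C_0(L)$ for a countable locally compact $L$ with $L^{(\omega)}=\emptyset$. Put $Y=C([0,\omega^\omega])$. Then $E\oplus Y$ is a hyperplane of $C(K')$, where $K'$ is a countable compact space whose $\omega$-th derivative is finite and nonempty. By~\cite{BP} we have $C(K')\simeq Y$, and $Y$ is isomorphic to its hyperplanes. So $E\oplus Y\simeq Y$, and
\[
X_I\oplus Y\simeq X_I\oplus E\oplus Y\sim E\oplus Y\simeq Y .
\]

b) Suppose that the identity of $X_I$ factors through $X_{I'}\oplus_\infty C(K)$ with constant $\lambda$, and let $i\in I\setminus I'$. The summands $X_j$ of $X_{I'}$ with $j<i$ form a space which is zero or $2(N_{i-1}+1)$-isomorphic to $c_0$. Those with $j>i$ form a space $Z$ as in Lemma~\ref{l:linear}. That lemma, applied to $X_i$, gives $N_i/7\leq2\lambda(N_{i-1}+1)$, that is, $i\leq14\lambda$. So $I\setminus I'$ is finite.
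\end{proof}

\section{Concluding remarks}\label{s:concluding}

\begin{cor}\label{c:dichotomy}
Let $K$ be an infinite compact metric space.
\begin{itemize}
\item[a)] If $K^{(\omega)}=\emptyset$, then $C(K)$ is determined by its Lipschitz structure.
\item[b)] If $K^{(\omega)}\neq\emptyset$, then there are continuum many pairwise non-isomorphic Banach spaces Lipschitz homeomorphic to $C(K)$. They can be chosen so that their duals are isometric to $C(K)^*$ and none of them is isomorphic to a complemented subspace of any $C(L)$, $L$ compact.
\end{itemize}
\end{cor}

\begin{proof}
In case a) we have $C(K)\simeq c_0$, and the statement is the theorem of~\cite{GKL}.

In case b), the classification of separable $C(K)$ spaces gives $C(K)\simeq C(K)\oplus C([0,\omega^\omega])$. So $X_I\oplus_\infty C(K)\sim C(K)$ for every $I$, by Theorem~\ref{t:main}a). Let $I$ run through continuum many infinite subsets of $\N$ with pairwise finite intersections. By Theorem~\ref{t:main}b), the resulting spaces are pairwise non-isomorphic. The same statement with $I'=\emptyset$ shows that they are not complemented in any $C(L)$. Their duals are $\ell_1\oplus_1C(K)^*$, which is isometric to $C(K)^*$.
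\end{proof}

There are only continuum many separable Banach spaces up to isomorphism, so the number in b) cannot be improved.

\begin{rem}
The proof of b) uses only that $C(K)$ has a complemented subspace isomorphic to $C([0,\omega^\omega])$. It therefore applies to $C([0,\alpha])$ for every ordinal $\alpha\geq\omega^\omega$, countable or not.
\end{rem}

\begin{rem}
Our examples are not $C(K)$ spaces. So they say nothing about whether two Lipschitz homeomorphic separable $C(K)$ spaces must be isomorphic, which is~\cite[Problem~20]{BaudierLancien}. The length of the averages was essential in our use of Lemma~\ref{l:count}. We do not know whether every isometric predual $X$ of $\ell_1$ satisfies $X\oplus C(K)\sim C(K)$ for some countable compact $K$.
\end{rem}

\end{document}
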